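\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\qedsymbol}{$\diamond$}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\bs}{\backslash}
\newcommand{\head}[1]{\medskip\noindent{\bf #1. }}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\spr}{spr}

\title{Topological hidden symmetries and arithmeticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $M$ be a closed, smooth, aspherical $n$-manifold whose fundamental
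group $\Gamma$ is word-hyperbolic; any closed manifold of negative
curvature will do. A {\em hidden symmetry} of a Riemannian metric on $M$
is an isometry of a finite cover which does not come from an isometry of
$M$. Farb and Weinberger \cite{FW1} proved that on an arithmetic
manifold only the locally symmetric metric has infinitely many of these,
and that on a non-arithmetic irreducible locally symmetric manifold no
metric does. In \cite{FW2} they removed the assumption that $M$ is
locally symmetric to begin with.

In these theorems all of the symmetries must preserve a single metric.
The purpose of this paper is to show that, when $\Gamma$ is hyperbolic
and $n\geq 3$, no metric is needed.

\head{Hidden symmetries without a metric}
The {\em abstract commensurator} $\Comm(\Gamma)$ is the group of
isomorphisms between finite index subgroups of $\Gamma$, two being
identified if they agree on a finite index subgroup. It contains
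$\Gamma$, acting by conjugation.

\begin{definition}[Topological hidden symmetry]
A {\em topological hidden symmetry} of $M$ is a self-homotopy
equivalence of a finite connected cover of $M$ which is not homotopic to
a lift of a self-homotopy equivalence of $M$.
\end{definition}

A hidden symmetry of either kind determines a double coset of $\Gamma$
in $\Comm(\Gamma)$. We count hidden symmetries by these double cosets,
so that lifting one to a further cover does not produce a new one.

\begin{theorem}[Topological characterization of arithmeticity]
\label{thm:main}
Let $M$ be a closed, smooth, aspherical manifold of dimension $n\geq3$
with $\Gamma=\pi_1(M)$ word-hyperbolic. The following are equivalent.
\begin{enumerate}
\item $M$ has infinitely many topological hidden symmetries.
\item $[\Comm(\Gamma):\Gamma]=\infty$.
\item $M$ is homotopy equivalent to an arithmetic locally symmetric
manifold of negative curvature.
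\end{enumerate}
\end{theorem}

Since $\Comm(\Gamma)$ sees the symmetries of all metrics at once, we
also obtain bounds that are independent of the metric.

\begin{theorem}[Symmetry gap]
\label{thm:gap}
For each word-hyperbolic group $\Gamma$ there is a constant $C(\Gamma)$
such that the following hold for every closed, aspherical Riemannian
$n$-manifold $(M,h)$ with $\pi_1(M)\cong\Gamma$.
\begin{enumerate}
\item If $n\geq2$, then $[\Isom(\widetilde M,h):\Gamma]>C(\Gamma)$ if
and only if $h$ is locally symmetric.
\item If $n\geq3$, then $h$ has more than $C(\Gamma)$ hidden symmetries
if and only if $(M,h)$ is an arithmetic locally symmetric manifold.
\end{enumerate}
\end{theorem}

\head{Remarks}
\begin{enumerate}
\item For locally symmetric $M$, the equivalence of (2) and (3) in
Theorem \ref{thm:main} is Mostow rigidity combined with Margulis's
commensurator criterion \cite{Ma}. Hao \cite{Ha} proved a version of
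this criterion for those commensurations which preserve a given metric
on $\Gamma$ up to bounded error. His conclusion allows a totally
disconnected alternative.

\item Theorem \ref{thm:gap}(1) is the word-hyperbolic case of
Conjecture 1.6 of \cite{FW2}. That conjecture was known for locally
symmetric manifolds \cite{FW2}, for piecewise locally symmetric
manifolds (Nguyen Phan \cite{Ng}), and with a constant depending on
bounds for the Ricci curvature, injectivity radius and diameter of $h$
(van Limbeek \cite{Li}). We do not prove it for non-hyperbolic groups.
\end{enumerate}

\head{Two rigidity theorems}
Theorem \ref{thm:main} rests on the next two results. The first takes
the place of Mostow rigidity.

\begin{theorem}[Commensurations are uniform]
\label{thm:uniform}
Let $\Gamma$ be as in Theorem \ref{thm:main}. The action of $\Gamma$ on
its Cayley graph extends to a quasi-action of $\Comm(\Gamma)$. In
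particular there is a constant $K$ such that every isomorphism $\phi$
between finite index subgroups of $\Gamma$ is realized by a
$\phi$-equivariant $(K,K)$-quasi-isometry of $\Gamma$.
\end{theorem}

Here a {\em quasi-action} assigns to the group elements quasi-isometries
with uniform constants, which obey the group law up to uniformly bounded
error. The second assertion was conjectured by Lazarovich, Krishna and
Mj \cite{LKM} for all hyperbolic groups whose boundary is connected and
has no cut pair. For residually finite groups they proved that the {\em
average} distortion of $\phi$ is bounded.

\begin{theorem}[No profinite symmetry]
\label{thm:profinite}
Let $\Gamma$ be as in Theorem \ref{thm:main}, acting properly and
cocompactly on a connected, locally finite graph $Y$. Then each vertex
stabilizer in $\Aut(Y)$ acts on $\partial Y$ through a finite group.
\end{theorem}

This is a statement of Hilbert--Smith type. Mj \cite{Mj} proved it under
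a hypothesis on the Hausdorff dimension of $\partial\Gamma$. When
$\partial\Gamma$ is a manifold, it follows from the solution of the
Hilbert--Smith conjecture in a recent preprint of OpenAI \cite{OA}; but
$\partial\Gamma$ need not be a manifold \cite{DJ}. The central idea of
our proof, which is to cut a signature into equal integral parts using
characters, is taken from \cite{OA}. We carry it out with Fredholm
indices in place of Witt groups of sheaves, and we use no result of that
preprint.

In \S\ref{sec:average} we bound commensurations on average, and in
\S\ref{sec:uniform} we pass from this to a uniform bound. Theorem
\ref{thm:profinite} is proved in \S\ref{sec:profinite}, and the main
results in \S\ref{sec:main}. We end with some examples.

\section{Commensurations on average}
\label{sec:average}

In \S\S\ref{sec:average}--\ref{sec:profinite}, $M$ is as in Theorem
\ref{thm:main}. Theorems \ref{thm:uniform} and \ref{thm:profinite} for a
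double cover imply them for $M$, so we assume that $M$ is oriented. Put
$X=\widetilde M$, with a triangulation lifted from $M$, and put
$Z=\partial\Gamma$ and $\Delta=\Comm(\Gamma)$. By \cite{BM} and
\cite{Sw}, $Z$ has the \v Cech cohomology of $S^{n-1}$, is locally
connected, and has no cut point.

The countable group $\Delta$ acts faithfully on $Z$. For $g\in\Delta$
let $\Gamma_g=\Gamma\cap g^{-1}\Gamma g$. A map $f$ is {\em
$g$-equivariant} if $f\gamma=(g\gamma g^{-1})f$ for all
$\gamma\in\Gamma_g$. Fix a $g$-equivariant map $f_g:\Gamma\to\Gamma$. It
is a quasi-isometry with boundary map $g$.

Fix a finite generating set $S$. Let $E$ be the set of edges
$e=\gamma e_s$ of the Cayley graph, where $e$ runs from $\bar e:=\gamma$
to $\gamma s$. Let $C_0,C_1$ be the finitely supported real chains of
this graph. For a linear map $\psi$ of $C_1$, write $\psi(e',e)$ for the
coefficient of $e'$ in $\psi e$, and $|\psi|$ for the matrix of absolute
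values. A $g$-equivariant linear map of chains is bounded on every
$\ell^r$, with a bound depending on $g$. The letter $C$ will denote
constants which are independent of elements of $\Delta$.

\subsection{Straightening and duality}

Let $\R[\Gamma^{*+1}]$ be the homogeneous bar resolution. We need the
following theorem of Mineyev \cite{Mi}: {\em there is a
$\Gamma$-equivariant, augmentation-preserving chain map
$c:\R[\Gamma^{*+1}]\to C_*(X;\R)$ which is bounded for the $\ell^1$
norms in each degree $\geq2$.}

One consequence is that $M$ has positive simplicial volume, so that
isomorphic finite index subgroups of $\Gamma$ have the same index.
Applying this to $\Gamma_g$ and $g\Gamma_gg^{-1}$ gives
\begin{equation}\label{eq:unimodular}
|\Gamma\bs\Gamma g\Gamma|=|\Gamma g\Gamma/\Gamma|.
\end{equation}

\begin{lemma}[Bounded rows]\label{lem:rows}
There are augmentation-preserving chain maps $\psi_g:C_i\to C_i$, for
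$i=0,1$ and $g\in\Delta$, such that
$\psi_{\gamma g\gamma'}=\gamma\psi_g\gamma'$ for
$\gamma,\gamma'\in\Gamma$, and
$$\sum_{e\in E}|\psi_g(e',e)|\leq C\qquad\text{for all }g\in\Delta,\ e'\in E.$$
\end{lemma}

\begin{proof}
Fix an equivariant, augmentation-preserving chain map
$\iota:C_*(X)\to\R[\Gamma^{*+1}]$, and let
$\Phi=c\circ(f_{g^{-1}})_*\circ\iota$. The middle map sends simplices to
simplices. Since $n-1\geq2$, it follows that $\|\Phi\sigma\|_1\leq C$
for every $(n-1)$-simplex $\sigma$ of $X$. The map $\Phi$ is
$g^{-1}$-equivariant, and on real homology it induces the same map as a
homotopy equivalence between two finite covers of $M$. It therefore
sends the locally finite fundamental cycle $[X]$ to $\pm[X]$.

Finitely supported cochains on $X$ in degrees $n$ and $n-1$ are the
$0$-chains and $1$-chains of the dual graph of the triangulation, and
the augmentation is evaluation on $[X]$. So the transpose $\pm\Phi^T$ is
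a $g$-equivariant, augmentation-preserving chain map of the dual graph.
In degree one its rows have $\ell^1$ norm at most $C$. Compose it on
both sides with fixed equivariant, augmentation-preserving chain maps
between the dual graph and the Cayley graph. Use the result as $\psi_g$
for one $g$ in each double coset, and put
$\psi_{\gamma g\gamma'}=\gamma\psi_g\gamma'$. This is well defined by
$g$-equivariance.
\end{proof}

Put $a(g)=\sum_{s\in S}\|\psi_ge_s\|_1$, a function on
$\Gamma\bs\Delta$. Then $\|\psi_ge\|_1\leq a(g\bar e)$ for every edge
$e$. For a fixed $q>1$ and $J\in\ell^q(E)$, H\"older's inequality and
Lemma \ref{lem:rows} give
\begin{equation}\label{eq:holder}
(|\psi_g|\,|J|)^q\leq C\,|\psi_g|(|J|^q),\qquad
\bigl\|\,|\psi_g|\,|J|\,\bigr\|_q^q\leq C\sum_e a(g\bar e)|J(e)|^q .
\end{equation}

\subsection{Mass transport}

A {\em Hecke measure} is a $\Gamma$-bi-invariant function
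$\mu:\Delta\to[0,\infty)$ whose sum over $\Gamma\bs\Delta$ is $1$. By
(\ref{eq:unimodular}) its sum over $\Delta/\Gamma$ is also $1$. For
$F\geq0$ on $\Gamma\bs\Delta$ write
$\mu(F)=\sum_{u\in\Gamma\bs\Delta}\mu(u)F(u)$. Part (1) of the next
lemma is a linear analogue of the theorem of \cite{LKM}.

\begin{lemma}\label{lem:transport}
The following hold for every Hecke measure $\mu$.
\begin{enumerate}
\item $\mu(a)\leq C$. Hence
$\sum_{u\in\Gamma\bs\Delta}\mu(u)\bigl\|\,|\psi_u|\,|J|\,\bigr\|_q^q\leq C\|J\|_q^q$.
\item For $F\geq0$ on $\Gamma\bs\Delta$ and $J\geq0$ on $E$,
$$\sum_{x\in\Delta/\Gamma}\mu(x)\sum_eF(x\bar e)\,(|\psi_{x^{-1}}|J)(e)
\leq C\mu(F)\|J\|_1 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts come from grouping a sum over $\Delta$ into cosets in two
ways. First,
$$\mu(a)=\sum_{s,t\in S}\sum_{x\in\Delta}\mu(x)|\psi_x(e_t,e_s)|
=\sum_{t\in S}\sum_{x\in\Delta/\Gamma}\mu(x)\sum_e|\psi_x(e_t,e)|\leq C.$$
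The rest of (1) follows from (\ref{eq:holder}) and the right invariance
of $\mu$. For (2) we may take $J$ to be a single edge $e'$. The left
side is then
$$\sum_{s}\sum_{x\in\Delta}\mu(x)F(x)|\psi_{x^{-1}}(e_s,e')|
=\sum_{s}\sum_{x\in\Gamma\bs\Delta}\mu(x)F(x)
\sum_{\gamma\in\Gamma}|\psi_{x^{-1}}(e_s,\gamma e')|,$$
and the innermost sum is at most $C$.
\end{proof}

\section{Proof of Theorem \ref{thm:uniform}}
\label{sec:uniform}

We will make $\Delta$ act isometrically on a space of measures on $Z$.
We then show that $\Gamma$ acts properly there, and that a
$\Delta$-orbit lies within bounded distance of a $\Gamma$-orbit.

Fix a visual metric $\rho$ on $Z$ of diameter at most $1$. Thus
$\rho(\xi,\eta)\asymp\kappa^{(\xi|\eta)}$ for some $\kappa\in(0,1)$,
where Gromov products are based at $1$. Write $|x|$ for word length and
$|e|=|\bar e|$. Fix $p>1$ with $2|S|\kappa^p<1$, and let $q$ be the
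conjugate exponent. Then $w(e):=\kappa^{|e|}$ lies in $\ell^p(E)$.

\subsection{An invariant seminorm}

We use $\ell^p$-cohomology (compare \cite{BP}). Let
$$\mathcal D=\{b:\Gamma\to\R\ :\ db\in\ell^p(E)\},\qquad
B=\mathcal D/\ell^p(\Gamma).$$
As $\Gamma$ is nonamenable, $d\ell^p(\Gamma)$ is closed in $\ell^p(E)$.
So $B/\R=d\mathcal D/d\ell^p(\Gamma)$ is a reflexive Banach space. Let
$V$ be its dual. By Hahn--Banach, each $v\in V$ is {\em represented} by
some $J\in\ell^q(E)$, meaning that $v(b)=\langle db,J\rangle$, and one
can take $\|J\|_q=\|v\|$.

Suppose that two augmentation-preserving maps $C_0\to C_0$ are
$g$-equivariant on a finite index subgroup. Their difference is then
$\partial H$ with $H$ equivariant in the same sense, so their transposes
differ on $b\in\mathcal D$ by $H^Tdb\in\ell^p(\Gamma)$. Hence
$$g^*[b]:=[b\circ f_g]=[\psi_g^Tb]$$
defines a right action of $\Delta$ on $B$. Dually, $\Delta$ acts on the
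linear functionals on $B$, and on $V$. If $J$ represents $v$, then
$\psi_gJ$ represents $gv$.

Fix an everywhere positive Hecke measure $\tau$. Consider the Markov
chain on $\Gamma\bs\Delta$ which starts at the trivial coset and has
transition operator
$$TF(x)=\sum_{u\in\Gamma\bs\Delta}\tau(u)F(ux).$$
Its law $\tau_k$ at time $k$ is a Hecke measure, and so is
$\mu_k=(\tau_1+\dots+\tau_k)/k$. Fix a nonprincipal ultrafilter $\omega$
and define
$$N(v)=\lim_\omega\sum_{u\in\Gamma\bs\Delta}\mu_k(u)\|uv\|^q,\qquad
\|v\|_\Delta=\sup_{h\in\Delta}N(hv)^{1/q}.$$

\begin{proposition}[Invariance]\label{prop:invariant}
The function $\|\cdot\|_\Delta$ is a $\Delta$-invariant seminorm on $V$,
and $\|v\|_\Delta\leq C\|v\|$.
\end{proposition}

The proof adapts a martingale argument that is familiar from the theory
of stationary measures (see, e.g., \cite{GR}).

\begin{proof}
Only the inequality needs proof. By Lemma \ref{lem:transport}(1) we have
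$\tau(x)T^ja(x)\leq\tau_{j+1}(a)\leq C$. So
$$L=\lim_\omega\frac1k\sum_{j=1}^kT^ja$$
is finite. Fatou's lemma gives $TL\leq L$, and therefore
$\tau_k(L)\leq L(1)\leq C$. If $J$ represents $v$, then averaging
(\ref{eq:holder}) gives
\begin{equation}\label{eq:NL}
N(gv)\leq C\sum_eL(g\bar e)|J(e)|^q\qquad(g\in\Delta).
\end{equation}
The limit passes through the sum because only finitely many cosets
$\Gamma g\bar e$ occur.

Fix $h\in\Delta$. Let $\Omega\subset\Gamma\bs\Delta$ be the set of $x$
such that $L(h'x)>L(x)+1$ for some $h'\in\Gamma h\Gamma$. Along the
Markov chain $L$ is a nonnegative supermartingale, so it converges
almost surely. From a state in $\Omega$ it jumps by more than $1$ with
probability at least $\tau(h)$. Hence $\tau_k(\Omega)\to0$. Since also
$\tau(h)L(hx)\leq TL(x)\leq L(x)$, we have
$$L(hx)\leq L(x)+1+\tau(h)^{-1}(L1_\Omega)(x)\qquad(x\in\Delta).$$

Let $J$ represent $v$, with $\|J\|_q=\|v\|$. For $x\in\Delta/\Gamma$ put
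$$Q_x(F,J)=\sum_eF(x\bar e)\,|(\psi_{x^{-1}}J)(e)|^q.$$
Write $hv=(hx)(x^{-1}v)$ and apply (\ref{eq:NL}). For every $x$ we
obtain
\begin{equation}\label{eq:two}
N(hv)\leq C\,Q_x(L+1,J)+C\tau(h)^{-1}Q_x(L1_\Omega,J).
\end{equation}
Now choose $x\in\Delta/\Gamma$ at random with law $\tau_k$. By
(\ref{eq:holder}) and Lemma \ref{lem:transport}(2), the expectation of
$Q_x(F,J)$ is at most $C\tau_k(F)\|J\|_q^q$. So with probability at
least $1/2$ the first term of (\ref{eq:two}) is at most $C\|v\|^q$. The
left side does not depend on $x$, so it suffices to show that
$Q_x(L1_\Omega,J)\to0$ in probability as $k\to\infty$.

Write $J=J'+J''$ with $J'$ finitely supported, and let $t>0$. Consider
the event that $|(\psi_{x^{-1}}J')(e)|>t$ for some edge with
$x\bar e\in\Omega$. By Lemma \ref{lem:transport}(2) its probability is
at most $Ct^{-1}\|J'\|_1\tau_k(\Omega)$, which tends to $0$. Off this
event,
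$$Q_x(L1_\Omega,J)\leq2^qQ_x(L,J'')
+2^qt^{q-1}\sum_eL(x\bar e)|(\psi_{x^{-1}}J')(e)|.$$
The expectation of the right side is at most
$C(\|J''\|_q^q+t^{q-1}\|J'\|_1)$, for every $k$. This is as small as we
please if we choose first $J'$ and then $t$.
\end{proof}

\subsection{Properness}

So far nothing prevents $\|\cdot\|_\Delta$ from being zero. We test it
on measures at infinity; a related cocycle appears in \cite{Ni}.

For $b\in\mathcal D$, let $b_\infty(\xi)$ be the limit of $b$ along a
geodesic ray to $\xi$, if it exists. Since $db$ tends to zero at
infinity, this is also the limit along any sequence going to infinity
near the ray. So $b_\infty$ depends only on $[b]\in B$. By the Morse
lemma, $(g^*b)_\infty(\xi)=b_\infty(g\xi)$ whenever either side exists.

Let $\nu$ be a Patterson--Sullivan probability measure on $Z$. By
\cite{Co} there is $\alpha>0$ such that balls of radius $r$ have measure
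at most $Cr^\alpha$. The {\em shadow} of an edge $e$ is the set of
endpoints of geodesic rays from $1$ which traverse $e$. It has diameter
at most $C\kappa^{|e|}$; let $I(e)$ be its measure. If $I_k$ is the
restriction of $I$ to the edges with $|e|=k$, then
\begin{equation}\label{eq:I}
\|I_k\|_1\leq C,\qquad\|I_k\|_\infty\leq C\kappa^{\alpha k}.
\end{equation}
In particular $I\in\ell^q(E)$. Summing $|db|$ along rays from
$y\in\Gamma$ shows that $b_\infty$ exists $y\nu$-almost everywhere, and
that
\begin{equation}\label{eq:trace}
\int|b_\infty-b(y)|\,d(y\nu)\leq\langle|db|,yI\rangle\leq C\|db\|_p .
\end{equation}
So $\nu$ defines a functional $b\mapsto\int b_\infty\,d\nu$ on $B$. Its
translate by $g\in\Delta$ is integration against the measure $g\nu$, and
the difference of any two translates lies in $V$.

For a probability measure $\lambda$ on $Z$, define its {\em spread} to
be $\spr(\lambda)=\iint\rho\,d\lambda\,d\lambda$. For each $x\in\Gamma$
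choose $\xi_x\in Z$ so that a ray from $1$ to $\xi_x$ passes within $C$
of $x$. If $x,x'$ are adjacent, then
$\rho(\xi_x,\xi_{x'})\leq C\kappa^{|x|}$.

\begin{lemma}\label{lem:spread}
There is $c_0>0$ with the following properties.
\begin{enumerate}
\item Each coset in $\Gamma\bs\Delta$ contains an element $u$ with
$\spr(u\nu)\geq c_0$.
\item For each $R$ there is $\delta>0$ such that, for $u,u'\in\Delta$,
if $\spr(u\nu)\geq c_0$ and $\spr(u'\nu)\leq\delta$ then
$\|u'\nu-u\nu\|>R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The measure $\lambda=g\nu$ has no atoms. So there is a ball
$B(\zeta,r)$ of measure at least $1/2$, with $0<r\leq1$, such that every
ball of radius $r/2$ has measure less than $1/2$. Let $x$ lie on a ray
to $\zeta$, with $\kappa^{|x|}\asymp r$. The pairs $(\xi,\eta)$ with
$\xi\in B(\zeta,r)$ and $\rho(\xi,\eta)\geq r/2$ have measure at least
$1/4$. The geodesic joining such a pair passes within $C$ of $x$, so
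$\rho(x^{-1}\xi,x^{-1}\eta)\geq1/C$. Take $u=x^{-1}g$.

(2) Let $\delta<1/2$, and choose $\zeta$ with
$\int\rho(\zeta,\cdot)\,d(u'\nu)\leq\delta$. Put
$$b(x)=-\log\bigl(\delta+\rho(\xi_x,\zeta)+\kappa^{|x|}\bigr),
\qquad\text{so that}\quad b_\infty=-\log(\delta+\rho(\cdot,\zeta)).$$
We have $\rho(\xi_x,\zeta)+\kappa^{|x|}\asymp\kappa^{(x|\zeta)}$. There
are at most $C(2|S|)^k$ edges $e$ with $j\leq(\bar e|\zeta)<j+1$ and
$|e|=j+k$, and on each of them
$|db(e)|\leq C\kappa^{j+k}/(\delta+\kappa^j)$. Summing over $k$ and $j$
gives $\|db\|_p^p\leq C\log(1/\delta)$.

By Jensen's inequality, $\int b_\infty\,d(u'\nu)\geq-\log(2\delta)$. On
the other hand $\int\rho(\zeta,\cdot)\,d(u\nu)\geq c_0/2$, so the set
where $\rho(\zeta,\cdot)\geq c_0/4$ has $u\nu$-measure at least $c_0/4$.
Hence $\int b_\infty\,d(u\nu)\leq(1-c_0/4)\log(1/\delta)+C$, and so
$$\|u'\nu-u\nu\|\geq
\frac{(c_0/4)\log(1/\delta)-C}{C(\log(1/\delta))^{1/p}}.$$
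This tends to infinity as $\delta\to0$.
\end{proof}

\begin{proposition}[Properness]\label{prop:proper}
For each $R$, only finitely many $y\in\Gamma$ satisfy
$\|y\nu-\nu\|_\Delta\leq R$.
\end{proposition}

\begin{proof}
Let $u\in\Delta$, $y\in\Gamma$ and $\xi,\eta\in Z$. The function
$b(x)=\rho(\xi_x,u\eta)$ satisfies $|db|\leq Cw$. So $b'=\psi_u^Tb$
satisfies $|db'|\leq C|\psi_u|^Tw$, and
$b'_\infty(\xi)-b'_\infty(\eta)=\rho(u\xi,u\eta)$. Thus
$\rho(u\xi,u\eta)$ is at most $C$ times the sum of $|\psi_u|^Tw$ along
rays from $y$ to $\xi$ and to $\eta$. Integrating gives
$$\spr(uy\nu)\leq C\langle w,|\psi_u|\,yI\rangle .$$

For a finite set $F\subset\Gamma$, let $I_F=|F|^{-1}\sum_{y\in F}yI$. By
(\ref{eq:I}), the average of the $yI_k$ over $F$ has $\ell^1$ norm at
most $C$ and $\ell^\infty$ norm at most
$C\min(\kappa^{\alpha k},1/|F|)$. Therefore $\|I_F\|_q\to0$ as
$|F|\to\infty$. H\"older's inequality and Lemma \ref{lem:transport}(1)
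give, for any choice of coset representatives $u$,
$$\frac1{|F|}\sum_{y\in F}\sum_{u\in\Gamma\bs\Delta}\mu_k(u)\spr(uy\nu)
\leq C\|I_F\|_q .$$
Choose the representatives as in Lemma \ref{lem:spread}(1).

Suppose that $\|y\nu-\nu\|_\Delta\leq R$ for all $y\in F$. Then
$N(y\nu-\nu)\leq R^q$, so for some $k$ the same average of
$\|uy\nu-u\nu\|^q$ is at most $R^q+1$. By Markov's inequality some pair
$(u,y)$ satisfies both
$$\spr(uy\nu)\leq3C\|I_F\|_q\quad\text{and}\quad
\|uy\nu-u\nu\|^q\leq3(R^q+1).$$
If $|F|$ is large, this contradicts Lemma \ref{lem:spread}(2).
\end{proof}

\subsection{Coboundedness}

We now use $n\geq3$ a second time. Since $\Gamma$ is cocompact on
distinct triples in $Z$, there is $\epsilon>0$ such that every such
triple has an $\epsilon$-separated $\Gamma$-translate. Fix an
$\epsilon$-separated triple $\theta=(\theta_1,\theta_2,\theta_3)$. Call
an open subset of $Z$ {\em $\delta$-fine} if its components have
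diameter at most $\delta$.

\begin{lemma}\label{lem:fine}
There is $\delta>0$ with the following property. If $g$ is a
homeomorphism of $Z$ with $g\theta$ $\epsilon$-separated, and if $O,O'$
are $\delta$-fine, then $O'\cup g^{-1}O\neq Z$.
\end{lemma}

\begin{proof}
For small $\delta<\epsilon/3$, any two points at distance at least
$\epsilon/3$ from a set $U$ of diameter at most $\delta$ lie in a
connected set missing $U$. This follows by compactness, since $Z$ is
locally connected and the complement of each point is path connected.

Suppose that $O'\cup g^{-1}O=Z$. Take a finite cover of $Z$ by
components of these two sets. Its nerve is a connected graph. The
members of the cover are open and connected, so $H^1$ of the nerve
injects into $\check H^1(Z)=0$. Thus the nerve is a tree. Choose members
$U_i\ni\theta_i$, and let $U$ be their median in this tree. Every
connected set containing two of the $\theta_i$ meets $U$, since the
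members that it meets span a subtree.

One of $U$ and $gU$ has diameter at most $\delta$; by symmetry say it is
$U$. At most one $\theta_i$ is within $\epsilon/3$ of $U$. The other two
then lie in a connected set missing $U$, a contradiction.
\end{proof}

\begin{proposition}[Coboundedness]\label{prop:cobounded}
For each $g\in\Delta$ there is $y\in\Gamma$ with
$\|g\nu-y\nu\|_\Delta\leq C$.
\end{proposition}

\begin{proof}
Multiplying $g$ on the left by an element of $\Gamma$, we may assume
that $g\theta$ is $\epsilon$-separated. We show that $y=1$ then works.

By Hahn--Banach there is a linear functional $\beta$ on $V$ with
$|\beta|\leq\|\cdot\|_\Delta$ and
$\beta(g\nu-\nu)=\|g\nu-\nu\|_\Delta$. By Proposition
\ref{prop:invariant}, both $\beta$ and $\beta\circ g$ have norm at most
$C$. By reflexivity they are given by functions $b,b'\in\mathcal D$ with
$\|db\|_p,\|db'\|_p\leq C$. After adding a constant to $b'$ we have
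$[b']=g^*[b]$ in $B$. By (\ref{eq:trace}),
$$\|g\nu-\nu\|_\Delta=\int b'_\infty\,d\nu-\int b_\infty\,d\nu
\leq|b'(1)-b(1)|+C.$$

Call an edge {\em heavy} if $|db(e)|^p>t\kappa^{|e|}$. The sum of
$\kappa^{|e|}$ over the heavy edges is at most $C/t$. So their shadows
are covered by open balls whose diameters sum to at most $C/t$. Let $O$
be the union of these balls. Fix $t$ so that $C/t\leq\delta$, with
$\delta$ as in Lemma \ref{lem:fine}; then $O$ is $\delta$-fine. A ray
from $1$ to a point $\xi\notin O$ has no heavy edge. Hence
$b_\infty(\xi)$ exists, and $|b_\infty(\xi)-b(1)|\leq C$.

Construct $O'$ from $b'$ in the same way. By Lemma \ref{lem:fine} there
is $\xi\notin O'$ with $g\xi\notin O$. Since
$b'_\infty(\xi)=b_\infty(g\xi)$, we conclude that $|b'(1)-b(1)|\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
For $g\in\Delta$ and $y\in\Gamma$, use Proposition \ref{prop:cobounded}
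to choose $g\cdot y\in\Gamma$ with
$\|gy\nu-(g\cdot y)\nu\|_\Delta\leq C$. By Proposition
\ref{prop:proper}, a bound on $\|y\nu-y'\nu\|_\Delta$ gives a bound on
$d(y,y')$. Since the seminorm is $\Delta$-invariant, the distances
$$d(g\cdot y,\,g\cdot ys),\qquad d(g\cdot(h\cdot y),\,gh\cdot y),\qquad
d(\gamma\cdot y,\,\gamma y)$$
are bounded independently of $g,h\in\Delta$, $\gamma,y\in\Gamma$ and
$s\in S$. This is the required quasi-action.

Let $\phi:\Gamma_1\to\Gamma_2$ represent $g$. Restrict
$y\mapsto g\cdot y$ to a set of representatives for
$\Gamma_1\bs\Gamma$, and extend it $\phi$-equivariantly. By the bounds
above, this changes the map by a uniformly bounded amount. This proves
the second assertion. It also shows that the quasi-action induces the
given action of $\Delta$ on $Z$.
\end{proof}

\section{Proof of Theorem \ref{thm:profinite}}
\label{sec:profinite}

Identify $\partial Y$ with $Z$. The kernel of the action of $\Aut(Y)$ on
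$Z$ has uniformly bounded orbits in $Y$, and we replace $Y$ by its
quotient by this kernel. If the theorem fails, then an infinite
profinite group acts continuously on $Y$ and faithfully on $Z$. Zelmanov
\cite{Ze} proved that every infinite compact group has an infinite
abelian subgroup. So there is an infinite {\em abelian} profinite group
$A$ acting in this way. Passing to a subgroup of index at most two, we
assume that $A$ acts trivially on $\check H^{n-1}(Z;\Z)=\Z$.

Let $P$ be a Rips complex of $Y$ with large parameter. By \cite{BM},
both $P$ and its compactification $\overline P=P\cup Z$ are
contractible. The group $A$ acts on $\overline P$, and $\Gamma$ acts
freely and cocompactly on $P$. So $P$ and $X$ are
$\Gamma$-equivariantly homotopy equivalent. The maps and homotopies
extend by the identity on $Z$, so $X\cup Z$ is contractible as well.

\subsection{An invariant signature}

Call a matrix indexed by simplices {\em controlled} if its entries are
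bounded and vanish beyond some distance from the diagonal. Let
$\mathcal H$ be the space of complex $\ell^2$ chains of $P$, in all
degrees. Let $\mathcal R$ be the norm closure of the controlled
operators on $\mathcal H$, and let $\mathcal R^A$ be the subalgebra
commuting with $A$.

We recall the analytic signature of Higson and Roe \cite{HR}. Let
$(C_*,\partial)$ be a controlled complex, with a controlled chain
homotopy equivalence $D:C^{n-*}\to C_*$ which is self-adjoint up to the
usual signs.\footnote{Complexes of length greater than $n$ are handled
by padding with zeros and shifting degrees by a multiple of $4$.} After
$D$ is multiplied by suitable powers of $i$, the operators
$B_\pm=\partial+\partial^*\pm D$ are self-adjoint and invertible on
$\ell^2$ chains. For even $n$, the {\em signature} is the difference of
the classes of their positive spectral projections. For odd $n$, it is
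the class of $B_+B_-^{-1}$ on chains of even degree. Higson and Roe
prove that its image in $K_n$ of the Roe algebra is invariant under
controlled homotopy equivalence, and that for $C_*(X)$ it is the coarse
index of the signature operator of $X$.

Transport the duality of $X$ to a duality $D$ on $C_*(P)$ by a
$\Gamma$-equivariant chain homotopy equivalence, and put
$$D'=\int_AaDa^{-1}\,da .$$
Then $D'$ is controlled, has the same symmetry as $D$, and commutes with
$A$. We claim that $D'$ is controlled homotopic to $D$. Let
$G:C_*(X)\to C_c^{n-*}(P)$ be a $\Gamma$-equivariant chain homotopy
equivalence. Since $A$ acts trivially on
$H^n_c(P)\cong\check H^{n-1}(Z)$, the controlled chain maps $DG$ and
$D'G$ from $C_*(X)$ to $C_*(P)$ agree on $H_0$. As $P$ is contractible
and cocompact, reduced cycles of bounded diameter and norm have fillings
of bounded diameter and norm. A controlled homotopy from $DG$ to $D'G$
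can therefore be built by induction on degree. This proves the claim.

The operators $B_\pm$ formed from $D'$ lie in $\mathcal R^A$. They
define a class $\sigma\in K_n(\mathcal R^A)$ which maps to the coarse
index of the signature operator of $X$.

A continuous function on $Z$ extends to $\overline P$, and then acts on
$\mathcal H$ by multiplication by its values at barycenters. Modulo
compact operators, this action is independent of the extension and
commutes with $\mathcal R$. We obtain a $*$-homomorphism
$$m:\mathcal R\otimes C(Z)\longrightarrow\mathcal Q$$
to the Calkin algebra of $\mathcal H$. So each $\beta\in K^{n-1}(Z)$
gives an integer $m_*(\sigma\times\beta)\in K_1(\mathcal Q)=\Z$.

This is Roe's pairing of a coarse index with the $K$-theory of a corona.
By \cite[Chapter 5]{Ro} it equals, up to sign, the index pairing of the
signature operator of $X$ with the image $\delta\beta\in K^n_c(X)$ of
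$\beta$ under the connecting map. As $X$ is contractible, the
Atiyah--Singer theorem shows that this index is a nonzero constant times
$\int_X\operatorname{ch}(\delta\beta)$. As $X\cup Z$ is contractible,
$\delta:\check H^{n-1}(Z;\Q)\to H^n_c(X;\Q)$ is an isomorphism. Thus
\begin{equation}\label{eq:nonzero}
m_*(\sigma\times\beta)\neq0\quad\text{whenever}\quad
0\neq\operatorname{ch}\beta\in\check H^{n-1}(Z;\Q).
\end{equation}

\subsection{Dividing the signature}

For every closed invariant set $Z'\subset Z$, pullback by the orbit map
$\pi$ is an isomorphism
\begin{equation}\label{eq:transfer}
\check H^*(Z'/A;\Q)\cong\check H^*(Z';\Q)^A
\end{equation}
(compare \cite{BRW}). Indeed the fibers of $\pi$ are totally
disconnected, so $\check H^*(Z';\Q)=H^*(Z'/A;\pi_*\Q)$, and averaging
over $A$ projects $\pi_*\Q$ onto the constant sheaf. We may therefore
fix $\beta\in K^{n-1}(Z/A)$ whose Chern character is a nonzero element
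of $\check H^{n-1}(Z/A;\Q)=\Q$.

The character group $\widehat A$ is an infinite torsion abelian group.
For $\Sigma\subset\widehat A$, let $\Pi_\Sigma$ be the projection of
$\mathcal H$ onto the sum of the isotypic subspaces for the characters
in $\Sigma$. It commutes with $\mathcal R^A$ and with the invariant
functions on $\overline P$. Each invariant function on $Z$ has an
invariant extension, by averaging. So $m_\Sigma=\Pi_\Sigma\,m$ is a
$*$-homomorphism $\mathcal R^A\otimes C(Z/A)\to\mathcal Q$. Define
$$i(\Sigma)=(m_\Sigma)_*(\sigma\times\beta)\in\Z .$$
This is a finitely additive function of $\Sigma$, and
$i(\widehat A)\neq0$ by (\ref{eq:nonzero}).

\begin{lemma}\label{lem:translate}
We have $i(\chi\Sigma)=i(\Sigma)$ for all $\chi\in\widehat A$ and
$\Sigma\subset\widehat A$.
\end{lemma}

\begin{proof}
Since $A$ is faithful on $Z$, the characters which are trivial on the
stabilizer of some point of $Z$ generate $\widehat A$. So we may assume
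that $\chi$ is trivial on the stabilizer of a point $z$. Extend
$az\mapsto\chi(a)^{-1}$ continuously to $\overline P$ and average. This
gives $u_0\in C(\overline P)$ with $u_0(ax)=\chi(a)^{-1}u_0(x)$ and
$u_0(z)=1$. Put $u=u_0/\max(|u_0|,1/2)$. Then $|u|\leq1$ and
$u\Pi_\Sigma=\Pi_{\chi\Sigma}u$. Also $|u|=1$ on the nonempty, open,
invariant set $W=\{\xi\in Z:|u_0(\xi)|>1/2\}$.

On the ideal $\mathcal R^A\otimes C_0(W/A)$, the unitary
$$\begin{pmatrix}u&(1-|u|^2)^{1/2}\\-(1-|u|^2)^{1/2}&\bar u\end{pmatrix}$$
therefore conjugates $m_\Sigma\oplus0$ to $m_{\chi\Sigma}\oplus0$. So
the two maps agree on the $K$-theory of this ideal. It remains to show
that some nonzero multiple of $\beta$ comes from $K_c^{n-1}(W/A)$.
Equivalently, $\beta$ should restrict to a torsion class on
$(Z\setminus W)/A$.

The generator of $\check H^{n-1}(Z;\Q)$ has positive degree, so it
vanishes on a neighborhood of any point. Since $\Gamma$ acts on $Z$ as a
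minimal convergence group, some element of $\Gamma$ carries
$Z\setminus W$ into such a neighborhood. So the generator vanishes on
$Z\setminus W$. By (\ref{eq:transfer}), $\operatorname{ch}\beta$
vanishes on $(Z\setminus W)/A$, as required.
\end{proof}

Now choose a finite subgroup $F<\widehat A$ with $|F|>|i(\widehat A)|$,
and let $\Sigma$ be a set of representatives for $\widehat A/F$. Lemma
\ref{lem:translate} gives $i(\widehat A)=|F|\,i(\Sigma)$. This is
impossible, since $i(\widehat A)\neq0$. Theorem \ref{thm:profinite}
follows. \hfill$\diamond$

\section{Proof of the main results}
\label{sec:main}

\subsection{Proof of Theorem \ref{thm:main}}

That (1) implies (2) is immediate from the way we count.

\head{(2) implies (3)}
We use the following theorem of Margolis \cite{Mar}, which builds on
\cite{Fu} and \cite{CCMT}. {\em A cobounded quasi-action on a proper,
non-elementary hyperbolic space, fixing no boundary point, is
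quasi-conjugate either to a cocompact isometric action on a rank one
symmetric space of noncompact type, or to an action on a connected,
locally finite graph.} Apply this to the quasi-action of $\Delta$ given
by Theorem \ref{thm:uniform}. In either case the resulting action of
$\Delta$ is faithful on the boundary, and its restriction to $\Gamma$ is
proper and cocompact.

Suppose that $\Delta$ acts on a graph. Its vertex stabilizers are then
finite, by Theorem \ref{thm:profinite}. As $\Gamma$ has finitely many
orbits of vertices, $[\Delta:\Gamma]<\infty$, contrary to (2).

Hence $\Delta$ embeds in $\Isom(H)$ for a rank one symmetric space $H$.
There $\Gamma$ is a torsion-free cocompact lattice of infinite index in
its commensurator. By Margulis's criterion \cite{Ma} it is arithmetic,
and $M$ is homotopy equivalent to $\Gamma\bs H$.

\head{(3) implies (1)}
This is essentially \cite[Proposition 1.3]{FW1}; we check it for our way
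of counting. We may assume that $M=\Gamma\bs H$. The commensurator of
$\Gamma$ is dense in the identity component of $\Isom(H)$. Fix
$\gamma\in\Gamma\setminus\{1\}$, and choose $g_k\to1$ in the
commensurator so that the elements $g_k\gamma g_k^{-1}$ are distinct.
The element $g_k\gamma g_k^{-1}$ normalizes a finite index subgroup of
$\Gamma$, namely the normal core of $\Gamma\cap g_k\Gamma g_k^{-1}$ in
$g_k\Gamma g_k^{-1}$. So it induces an isometry of a finite cover of
$M$. These elements converge, so they meet infinitely many double cosets
of $\Gamma$. Only finitely many double cosets meet the normalizer of
$\Gamma$, and the others give hidden symmetries. \hfill$\diamond$

\subsection{Proof of Theorem \ref{thm:gap}}

Let $\Lambda=\Isom(\widetilde M,h)$. By \cite[Corollary 1.4]{FW2}, the
metric $h$ is locally symmetric if and only if $\Lambda$ is not
discrete, that is, if and only if $[\Lambda:\Gamma]=\infty$. So for (1)
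we must bound $[\Lambda:\Gamma]$ when it is finite. If $n=2$, the
classical bound on Euler characteristics of hyperbolic orbifolds gives
$[\Lambda:\Gamma]\leq84|\chi(M)|$.

Let $n\geq3$. Conjugation gives a homomorphism $\Lambda\to\Delta$, and
we claim that it is injective. An element $\lambda$ of the kernel
centralizes a finite index subgroup $\Gamma'<\Gamma$. It thus induces a
periodic map of $\Gamma'\bs\widetilde M$ which is trivial in
$\Out(\Gamma')$. Borel \cite{Bo} proved that such a map of a closed
aspherical manifold with centerless fundamental group is the identity.
So $\lambda$ lies in the center of $\Gamma'$, and $\lambda=1$.

If $[\Delta:\Gamma]$ is finite, take it to be $C(\Gamma)$. Otherwise
$\Delta<\Isom(H)$ as above, and $\Lambda$ is a lattice there. By
Kazhdan--Margulis \cite{KM}, the covolumes of lattices in $\Isom(H)$
have a lower bound $v_H>0$. Take
$C(\Gamma)=\operatorname{vol}(\Gamma\bs H)/v_H$. This proves (1).

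For (2), the number of hidden symmetries of $h$ is at most
$[\Lambda:\Gamma]$ and at most $[\Delta:\Gamma]$. If it exceeds
$C(\Gamma)$, then $h$ is locally symmetric and $[\Delta:\Gamma]=\infty$.
By Mostow rigidity and Margulis's criterion, $(M,h)$ is arithmetic. The
converse was shown in the proof that (3) implies (1). \hfill$\diamond$

\section{Examples}

\subsection{Gromov--Thurston manifolds}

In each dimension $n\geq4$, Gromov and Thurston \cite{GT} constructed
closed, negatively curved manifolds which are not homotopy equivalent to
locally symmetric ones. They are branched covers of arithmetic
manifolds, and the base has infinitely many hidden symmetries. By
Theorem \ref{thm:main} the branched cover has only finitely many, even
topologically. Further, $\Comm(\Gamma)$ is itself a hyperbolic group. It
contains a copy of every group which is abstractly commensurable with
$\Gamma$ and has no nontrivial finite normal subgroup.

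\subsection{Two near counterexamples}

Theorem \ref{thm:uniform} fails for surfaces, since the powers of a Dehn
twist are not uniform quasi-isometries. The proof breaks down in Lemma
\ref{lem:rows}, because straightening is unbounded in degree one, and
again in Lemma \ref{lem:fine}, because $\check H^1(S^1)\neq0$.

Next consider the double of a cusped arithmetic hyperbolic $3$-manifold.
Farb and Weinberger \cite[\S4.2]{FW1} observed that it has infinitely
many topological hidden symmetries, although it is not locally
symmetric. Its fundamental group is hyperbolic relative to abelian
subgroups, so in Theorem \ref{thm:main} hyperbolicity cannot be weakened
to relative hyperbolicity. This manifold splits along tori, which
suggests the following.

\begin{question}
Let $M$ be a closed aspherical manifold of dimension $n\geq3$, with
$\Gamma=\pi_1(M)$ hyperbolic relative to subgroups of cohomological
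dimension at most $n-2$. If $[\Comm(\Gamma):\Gamma]=\infty$, must $M$ be
homotopy equivalent to an arithmetic manifold?
\end{question}

\begin{thebibliography}{CCMT}
\small

\bibitem[BM]{BM} M. Bestvina and G. Mess, The boundary of negatively
curved groups, {\em J. Amer. Math. Soc.} 4 (1991).

\bibitem[Bo]{Bo} A. Borel, On periodic maps of certain $K(\pi,1)$, in
{\em Collected Papers}, Vol. III, Springer, 1983.

\bibitem[BP]{BP} M. Bourdon and H. Pajot, Cohomologie $\ell_p$ et
espaces de Besov, {\em J. Reine Angew. Math.} 558 (2003).

\bibitem[BRW]{BRW} G. Bredon, F. Raymond and R. Williams, $p$-adic
groups of transformations, {\em Trans. Amer. Math. Soc.} 99 (1961).

\bibitem[CCMT]{CCMT} P.-E. Caprace, Y. Cornulier, N. Monod and R.
Tessera, Amenable hyperbolic groups, {\em J. Eur. Math. Soc.} 17 (2015).

\bibitem[Co]{Co} M. Coornaert, Mesures de Patterson--Sullivan sur le
bord d'un espace hyperbolique au sens de Gromov, {\em Pacific J. Math.}
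159 (1993).

\bibitem[DJ]{DJ} M. Davis and T. Januszkiewicz, Hyperbolization of
polyhedra, {\em J. Differential Geom.} 34 (1991).

\bibitem[FW1]{FW1} B. Farb and S. Weinberger, Hidden symmetries and
arithmetic manifolds, {\em Contemp. Math.} 387 (2005).

\bibitem[FW2]{FW2} B. Farb and S. Weinberger, Isometries, rigidity and
universal covers, {\em Ann. of Math.} 168 (2008).

\bibitem[Fu]{Fu} A. Furman, Mostow--Margulis rigidity with locally
compact targets, {\em Geom. Funct. Anal.} 11 (2001).

\bibitem[GT]{GT} M. Gromov and W. Thurston, Pinching constants for
hyperbolic manifolds, {\em Invent. Math.} 89 (1987).

\bibitem[GR]{GR} Y. Guivarc'h and A. Raugi, Fronti\`ere de Furstenberg,
propri\'et\'es de contraction et th\'eor\`emes de convergence, {\em Z.
Wahrsch. Verw. Gebiete} 69 (1985).

\bibitem[Ha]{Ha} Y. Hao, Arithmeticity and geometric commensurators,
arXiv:2412.07614.

\bibitem[HR]{HR} N. Higson and J. Roe, Mapping surgery to analysis I:
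Analytic signatures; II: Geometric signatures, {\em $K$-Theory} 33
(2005).

\bibitem[KM]{KM} D. Kazhdan and G. Margulis, A proof of Selberg's
hypothesis, {\em Mat. Sb.} 75 (1968).

\bibitem[LKM]{LKM} N. Lazarovich, S. Krishna M S and M. Mj, Average
distortion of commensurators of hyperbolic groups, arXiv:2606.27085.

\bibitem[Li]{Li} W. van Limbeek, Symmetry gaps in Riemannian geometry
and minimal orbifolds, {\em J. Differential Geom.} 105 (2017).

\bibitem[Mar]{Mar} A. Margolis, Discretisable quasi-actions I:
Topological completions and hyperbolicity, arXiv:2207.04401.

\bibitem[Ma]{Ma} G. A. Margulis, {\em Discrete subgroups of semisimple
Lie groups}, Springer, 1991.

\bibitem[Mi]{Mi} I. Mineyev, Straightening and bounded cohomology of
hyperbolic groups, {\em Geom. Funct. Anal.} 11 (2001).

\bibitem[Mj]{Mj} M. Mj, Pattern rigidity and the Hilbert--Smith
conjecture, {\em Geom. Topol.} 16 (2012).

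\bibitem[Ng]{Ng} T. T. Nguyen Phan, Minimal orbifolds and (a)symmetry of
piecewise locally symmetric manifolds, arXiv:1110.0438.

\bibitem[Ni]{Ni} B. Nica, Proper isometric actions of hyperbolic groups
on $L^p$-spaces, {\em Compos. Math.} 149 (2013).

\bibitem[OA]{OA} OpenAI, The Hilbert--Smith conjecture in every finite
dimension, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Ro]{Ro} J. Roe, Coarse cohomology and index theory on complete
Riemannian manifolds, {\em Mem. Amer. Math. Soc.} 104 (1993), no. 497.

\bibitem[Sw]{Sw} G. A. Swarup, On the cut point conjecture, {\em
Electron. Res. Announc. Amer. Math. Soc.} 2 (1996).

\bibitem[Ze]{Ze} E. Zelmanov, On periodic compact groups, {\em Israel J.
Math.} 77 (1992).

\end{thebibliography}
\end{document}
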